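\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\bT}{\mathbf{T}}

\title[Closed hypersurfaces of constant mean curvature]
{Closed hypersurfaces of constant mean curvature
in complete manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complete manifold of finite volume and dimension at least three
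contains a smooth closed embedded hypersurface of constant mean curvature $H$,
for every sufficiently large $H$. Nothing is assumed about the curvature or the
ends, and the metric need not be generic. The hypersurfaces become dense as
$H\to\infty$. They are built around geodesic nets: recurrence of the geodesic
flow forces the existence of a compact embedded trivalent net which is
non-degenerate up to isometries.
\end{abstract}

\maketitle

\section{Introduction}

A complete surface of finite area always carries a closed geodesic
(\cite{Th}, \cite{Ba}). Chambers and Liokumovich \cite{CL} found a counterpart
in higher dimensions: a complete manifold of finite volume contains a minimal
hypersurface of finite area. Chambers, Dey, Liokumovich, Zhou and Zhu
\cite{CDLZZ} have recently extended this to prescribed mean curvature. In both
theorems the hypersurface may run out into the ends of the manifold, and in high
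dimensions it may be singular. In this article we construct hypersurfaces of
constant mean curvature which are compact, smooth and embedded.

Let $M^{n+1}$ be a smooth complete connected Riemannian manifold, and let
$\phi_t$ be the geodesic flow on its unit tangent bundle $SM$. We call $w\in SM$
\emph{recurrent} if $\phi_t(w)$ accumulates at $w$ both as $t\to+\infty$ and as
$t\to-\infty$.

\begin{theorem}\label{main}
Suppose that $n+1\geq3$ and that recurrent vectors are dense in $SM$. For every
compact set $A\subset M$ and every $\varepsilon>0$ there is a number $H_0$ with
the following property. For every $H\geq H_0$ the manifold $M$ contains a smooth
closed connected embedded hypersurface of constant mean curvature $H$, which
bounds a compact region and passes within $\varepsilon$ of every point of $A$.
\end{theorem}

\begin{remark}
Some comments on Theorem \ref{main} are in order.

1. The number of hypersurfaces with mean curvature $H$ that we obtain grows
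faster than any power of $H$ (see Section \ref{end}).

2. Small spheres of constant mean curvature are found near critical points of
the scalar curvature, and a manifold of finite volume need not have any. For
example, the metric $dt^2+\cosh^{-2}t\,(e^{2b(t)}dx^2+e^{-2b(t)}dy^2)$ on
$\R\times T^2$ has scalar curvature $R_0(t)-2b'(t)^2$, with $R_0$ bounded and
independent of $b$. A suitable $b$ makes this equal to $-C-e^t$.

3. The theorem falls short of the case $H=0$. We do not decide whether the
embedded minimal hypersurface of \cite{CL} can be replaced by a closed one (see
Section \ref{questions}).
\end{remark}

Recurrent vectors are dense whenever
$\liminf_{R\to\infty}\mathrm{Vol}(B_R(x))/R=0$ for some $x\in M$. This gives the
result announced in the title.

\begin{corollary}\label{cor}
Let $M$ be a complete non-compact manifold of finite volume and dimension at
least three. For every sufficiently large $H$ it contains a smooth closed
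embedded hypersurface $\Sigma_H$ of constant mean curvature $H$. These can be
chosen so that every non-empty open set meets $\Sigma_H$ for all large $H$.
\end{corollary}

The proof does not use min-max theory, and it needs no estimates at infinity.
The hypersurface is a necklace of small spheres, joined by thin necks and strung
along a stationary geodesic net. The net must be embedded, its angles must be
wide enough for the spheres not to collide, and it must survive small
perturbations. The main step is to produce such a net for an arbitrary metric.

\begin{theorem}\label{nets}
Under the hypotheses of Theorem \ref{main}, $M$ contains a compact connected
embedded stationary weighted geodesic net passing within $\varepsilon$ of every
point of $A$. Its vertices have valence at most three, all its angles exceed
$\pi/3$, and its only length-preserving Jacobi fields are the Killing fields
of $M$.
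\end{theorem}

Precise definitions are given in Section \ref{prelim}.

We now describe earlier work. The theorem of \cite{CDLZZ} applies in particular
to constants smaller than $\sup_v I(v)/v$, where $I$ is the isoperimetric
profile, and gives an almost embedded hypersurface of finite area. Song
\cite{So} obtained closed minimal hypersurfaces in manifolds which are thick at
infinity. In closed manifolds, hypersurfaces of constant mean curvature were
constructed by Zhou and Zhu \cite{ZZ} using min-max theory, and small spheres
were constructed by Ye \cite{Ye} and Pacard and Xu \cite{PX}.

Closest to our method are constructions of hypersurfaces which condense on
curves. Mazzeo and Pacard \cite{MP2} and Ma \cite{Ma} start from a
non-degenerate closed geodesic. Butscher and Mazzeo \cite{BM} and Butscher
\cite{Bu} start from curves and networks balanced by the gradient of the scalar
curvature. In all of these papers a suitable curve or network is a hypothesis.
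Gluing spheres and Delaunay surfaces along a balanced graph goes back to
Kapouleas \cite{Ka}, and to Breiner and Kapouleas \cite{BK} in higher
dimensions. We borrow from them the use of dislocations and the angle condition.
We also use the weighted spaces of Mazzeo and Pacard \cite{MP1}, and the flux
and reflection arguments of Korevaar, Kusner and Solomon \cite{KKS}.

Geodesic nets in manifolds with locally convex ends were found by Chambers,
Liokumovich, Nabutovsky and Rotman \cite{CLNR} (see also Beach \cite{Be}).
Liokumovich and Staffa \cite{LS} proved that nets are dense for generic metrics
on closed manifolds. Our nets come instead from convex duality, in the spirit of
Sullivan \cite{Su} and of the theory of tensegrities of Roth and Whiteley
\cite{RW}.

\section{Structure of proof}

\subsection{From recurrence to a rigid net.}
Think of a geodesic segment as a cable which pulls on its endpoints. If some
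system of forces cannot be produced by cables, then by duality there is a vector
field $X$ such that $\langle X,\dot\gamma\rangle$ is monotone along every
geodesic $\gamma$. Recurrence forces this quantity to be constant, so $X$ is a
Killing field. In Section \ref{sec:rigid} we use this to find a finite net whose
vertices can be moved freely. We include in the duality one more conserved
quantity. It guarantees that the net is a union of strands which turn only
slightly at each vertex.

\subsection{Making the net embedded and wide.}
The cables are long and may cross themselves. In Section \ref{sec:wide} we
replace each cable by a bundle of nearly parallel copies, and join the copies by
short ties. A slight tension in the ties removes all crossings. We then replace
each vertex by a small tree, in which all strands are tied to the strongest one
at nearly right angles. This proves Theorem \ref{nets}.

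\subsection{Stringing the beads.}
In Section \ref{sec:beads} we place spheres of radius $r=n/H$ along the net and
join them by necks. We solve the mean curvature equation up to finitely many
errors on each sphere, with estimates independent of the number of spheres. A
chain of spheres behaves like a very stiff spring. In Section \ref{sec:balance}
we show that the resulting system of springs is non-degenerate, and remove the
errors by a degree argument.

\subsection{Open questions}\label{questions}
The following questions remain.

1. Does every complete manifold of finite volume and dimension at least three
contain a closed embedded minimal hypersurface? Does it contain a closed
embedded hypersurface of every constant mean curvature $H>0$? Our $H_0$ is not
effective.

2. Does every such manifold contain infinitely many embedded minimal
hypersurfaces of finite area?

3. Do closed embedded hypersurfaces of large constant mean curvature exist in
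every complete manifold containing a good set in the sense of \cite{CL}?

\section{Preliminaries}\label{prelim}

Throughout, $n\geq2$, and $\kk$ is the finite-dimensional space of Killing
fields of $M$. Mean curvature is the sum of the principal curvatures.

\subsection{Nets}
A non-constant geodesic segment is \emph{admissible} if its endpoints are not
conjugate along it and its velocity curve in $SM$ is injective. This is an open
condition, and an admissible segment varies smoothly with its endpoints. It is
\emph{short} if it is also the unique minimizing segment between its endpoints.

A \emph{frame} is a finite connected graph without loops, together with a point
$x_v\in M$ for each vertex and an admissible segment for each edge. It need not
be embedded. The lengths $\ell_e$ of the edges are smooth functions of $x=(x_v)$
near the given position. Put
$$\bT_x=\bigoplus_vT_{x_v}M,\qquad b_e=-\nabla\ell_e\in\bT_x .$$
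The two non-zero components of $b_e$ are the unit vectors pointing into $e$ at
its ends. Let $\kk_x$ be the image of the evaluation map $\kk\to\bT_x$. Then
$b_e\in\kk_x^\perp$.

\begin{definition}
A \textbf{net} is a frame with tensions $T_e>0$ such that $\sum T_eb_e=0$. The
components of $T_eb_e$ are the \emph{forces} of $e$. We write $Q$ for the
Hessian of $\sum T_e\ell_e$.

Suppose that $\kk\to\bT_x$ is injective. A frame is \textbf{rigid} if
$\bigcap\ker d\ell_e=\kk_x$. A net is \textbf{regular} if
$\ker Q\cap\bigcap\ker d\ell_e=\kk_x$. It is \textbf{wide} if its vertices have
valence at most three and all angles between its edges exceed $\pi/3$.
\end{definition}

Rigidity means that the $b_e$ span $\kk_x^\perp$. Hence every position near that
of a rigid net carries a rigid net with nearby tensions. Regularity means that
the linearization $(\xi,\sigma)\mapsto-Q\xi+\sum\sigma_eb_e$ of $\sum T_eb_e$ is
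onto $\kk_x^\perp$. The implicit function theorem gives the following.

\begin{lemma}\label{ift}
Consider a regular net and a smooth section $\mu(x)\in\kk_x^\perp$. If
$-Q\xi+\sum\sigma_eb_e+\mu=0$, then there is a smooth family $(x(s),T(s))$
through the net, with initial velocity $(\xi,\sigma)$, such that
$\sum T_eb_e+s\mu=0$.
\end{lemma}

An element of $\ker Q\cap\bigcap\ker d\ell_e$ is a continuous vector field $\xi$
along the net which is a Jacobi field with constant tangential part on each
edge, and satisfies $\sum T_e\nabla_e\xi=0$ at each vertex. At a vertex of
valence two this says that $\xi$ is $C^1$. So regularity is preserved when edges
are subdivided into short pieces.

A frame is in \emph{general position} if its vertices are distinct points and no
two edges have a common tangent line. Then only finitely many pairs of distinct
points of the graph have the same image. If the graph has no multiple edges,
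general position is an open and dense condition. Indeed, of two edges one has an
endpoint which does not belong to the other, and this endpoint can be moved off
any bounded piece of the geodesic containing the other edge.

\subsection{Delaunay hypersurfaces}
For small $t>0$ let $\mathcal D_t\subset\R^{n+1}$ be the periodic hypersurface
of revolution whose non-constant profile $y(z)$ satisfies
\begin{equation}\label{first}
y^{n-1}(1+y'^2)^{-1/2}-y^n=t .
\end{equation}
It has mean curvature $n$. Its necks have radius $\epsilon\sim t^{1/(n-1)}$. Fix
$\rho>0$. By smooth dependence of solutions of ODEs on initial data, the part
$y\geq\rho$ of each bulge is a graph of size $O(t)$, in every $C^k$, over the
unit sphere with the same center.

The period $P(t)$ tends to $2$ as $t\to0$. Its derivative is asymptotic to a
positive multiple of $\log(1/t)$ if $n=2$, and of $t^{-(n-2)/(n-1)}$ if $n\geq3$
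(\cite[Appendix A]{Ka}, \cite[Appendix A]{BK}). We only use that
\begin{equation}\label{period}
P(t)\to2,\qquad P'(t)\to+\infty,\qquad tP'(t)\to0 .
\end{equation}

Let $\partial\Delta$ be a cross-section of a hypersurface, with conormal $\eta$,
spanned by a disc $\Delta$ whose normal $\nu_\Delta$ points to the same side.
The \emph{flux} of a Euclidean Killing field $Y$ is
\begin{equation}\label{flux}
\Phi(Y)=\frac1{|S^{n-1}|}\Big(\int_{\partial\Delta}\langle Y,\eta\rangle
-n\int_\Delta\langle Y,\nu_\Delta\rangle\Big).
\end{equation}
If the mean curvature is $n$, the first variation formula shows that $\Phi$
depends only on the homology class of the cross-section. The restriction of
$\Phi$ to constant fields is the \emph{flux vector}. By \eqref{first} the flux
vector of $\mathcal D_t$ is parallel to the axis and has length $t$. For small
$F\neq0$ we put
$$\Pi(F)=P(|F|)\,F/|F| .$$
This is the period vector of a Delaunay hypersurface with flux vector $F$.

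\section{Rigid nets from recurrence}\label{sec:rigid}

In this section and the next we assume that recurrent vectors are dense. Fix
$\theta=\frac1{100(n+2)}$.

\subsection{Stations and cables}
We refer to elements of $SM$ as \emph{stations}. For a station $s$ over the
point $x_s$ put $V_s=T_{x_s}M\oplus\R$. Let $V$ be the algebraic direct sum of
all $V_s$, and let $V_\cP$ be the sum over a set $\cP$ of stations.

A \emph{cable} from $s$ to $s'\neq s$ is an admissible unit speed segment
$\gamma:[0,l]\to M$ from $x_s$ to $x_{s'}$ with
$\angle(\dot\gamma(0),s)<\theta$ and $\angle(\dot\gamma(l),s')<\theta$. Its
\emph{load} is the element of $V$ equal to $(\dot\gamma(0),1)$ at $s$ and to
$-(\dot\gamma(l),1)$ at $s'$. Let $\cC$ be the convex cone generated by all
loads. A pair $(Y,u)\in\kk\oplus\R$ defines a linear functional on $V$, given by
$(Y(x_s),u)$ on $V_s$. Let $V^0$ be the common kernel of these functionals. Then
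$\cC\subset V^0$.

\begin{proposition}\label{finite}
There are a finite set $\cP$ of stations and a finite set of cables between
them, with at most one cable between any two stations, whose loads positively
span $V^0\cap V_\cP$. The set $\cP$ can be required to contain any given finite
set.
\end{proposition}

Say that $s$ is \emph{held} by a set $O\subset SM$ if there are finitely many
cables between $s$ and elements of $O$ whose loads at $s$ positively span $V_s$.
This persists when $s$, or the far ends of the cables, are moved slightly.

We will use the following observation.

\smallskip
$(*)$ \emph{Let $O\subset SM$ be open. Suppose that $w$ is a unit vector at
$x_s$ with $\angle(w,s)<\theta$, and that $\phi_{t_\pm}(w)\in O$ for some
$t_-<0<t_+$. Then $s$ is held by $O$.}
\smallskip

Indeed, if the orbit of $w$ is periodic we may take $|t_\pm|$ smaller than the
period. After changing $t_\pm$ slightly both segments are admissible. Choose
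$n+2$ affinely independent unit vectors $w_j$ at $x_s$ close to $w$. The cables
from $s$ to $\phi_{t_+}(w_j)$ and from $\phi_{t_-}(w_j)$ to $s$ have loads
$\pm(w_j,1)$ at $s$, and these positively span $V_s$.

In particular some non-empty open set $O_1\subset SM$ is held, through short
cables, by a finite set $\cP_0$. We may add any finite set to $\cP_0$. Let
$O_{k+1}$ be the union of $O_k$ and the set of stations held by $O_k$. These
sets are open.

\begin{lemma}\label{held}
$\bigcup_kO_k=SM$.
\end{lemma}

\begin{proof}
Call the union $O$. By $(*)$ with small $t_\pm$, a station at angle less than
$\theta$ from an element of $O$ lies in $O$. So $O$ is a union of fibers. By
completeness, the open set of vectors whose orbits meet $O$ intersects every
fiber. A recurrent vector in this set visits some $O_k$ at both positive and
negative times, so it lies in $O$ by $(*)$. Hence $O$ is dense. Finally, any
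station is held by $SM$, and we can move the far ends of the cables into the
dense set $O$.
\end{proof}

The \emph{rank} of a station is the least $k$ for which it lies in $O_k$.
Induction on the rank shows that
\begin{equation}\label{absorb}
V=V_{\cP_0}+\cC .
\end{equation}

\subsection{Monotone fields are Killing fields}

\begin{lemma}\label{killing}
Every linear functional $\Lambda$ on $V$ which is non-negative on $\cC$ is
defined by an element of $\kk\oplus\R$.
\end{lemma}

\begin{proof}
Let $\Lambda_s$ be the restriction of $\Lambda$ to $V_s$. All stations near a
given one are held by the same finite set, with loads which positively span
uniformly. So $\Lambda_s$ is locally bounded in $s$. Put $g(w)=\Lambda_w(w,1)$.
Using short cables from $w$ to $\phi_t(w)$ we see that $g$ is non-increasing
along the flow.

Suppose that $\Lambda$ takes the value $3a>0$ on the load of a cable $\gamma$
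from $s$ to $s'$. Fix a small $\delta>0$, and let $W$ be a small neighbourhood
of $\dot\gamma(-\delta)$. For $w\in W$ the short segment from $x_w$ to $x_s$ is
a cable from $w$ to $s$. Its end velocities are close to $w$ and
$\dot\gamma(0)$. By local boundedness, if $W$ is small enough then
$g(w)\geq\Lambda_s(\dot\gamma(0),1)-a$. In the same way
$g(\phi_{l+2\delta}(w))\leq\Lambda_{s'}(\dot\gamma(l),1)+a$. Thus $g$ drops by
at least $a$ after each visit to $W$. A recurrent vector in $W$ returns to $W$
at arbitrarily large times, which is impossible because $g$ is bounded on $W$.

So $\Lambda$ vanishes on $\cC$. It follows that $g$ is invariant under the flow,
and that $\Lambda_s(w,1)=g(\phi_\delta(w))=g(w)$ whenever $\angle(w,s)<\theta$.
Hence $g$ is locally affine, and therefore affine, on each fiber:
$g(w)=\langle X(x_w),w\rangle+u(x_w)$. Applying invariance to $w$ and to $-w$ we
find that $u$ is constant and that $\langle X,\dot\gamma\rangle$ is constant
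along every geodesic. This expresses $X$ smoothly, near any point, through its
values at $n+1$ nearby points. So $X$ is smooth, and it is a Killing field.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
We claim that $V^0\cap V_{\cP_0}\subset\cC$. If not, there is a linear
functional on the finite-dimensional space $V_{\cP_0}$ which is non-negative on
$\cC\cap V_{\cP_0}$ and does not vanish on $V^0\cap V_{\cP_0}$. By
\eqref{absorb} and the extension theorem of M.~Riesz, it extends to a functional
on $V$ which is non-negative on $\cC$. This contradicts Lemma \ref{killing}.

Choose finitely many cables whose loads generate a cone containing
$V^0\cap V_{\cP_0}$. Cut them into short cables, using their velocity vectors as
intermediate stations. Now go through the stations outside $\cP_0$ in order of
decreasing rank, including those created along the way. To a station of rank
$k\geq2$ attach cables which hold it by $O_{k-1}$, with far ends distinct from
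each other and from all stations chosen so far. To a station of rank $1$ attach
short cables which hold it by $\cP_0$. The process stops. Two short cables
between the same stations coincide, so there are no multiple edges.

Let $\cP$ be the resulting set of stations. Given an element of
$V^0\cap V_\cP$, we subtract positive combinations of the attached loads, in
order of decreasing rank, until what remains lies in $V^0\cap V_{\cP_0}$. The
remainder is a positive combination of the loads chosen first.
\end{proof}

\subsection{The base frame}\label{base}
Apply Proposition \ref{finite}. We include in $\cP$ enough stations for their
base points to be $\varepsilon/2$-dense in $A$, and for a Killing field which
vanishes at all but one of them to be zero. The dimension of $V^0\cap V_\cP$ is
then constant under small motions of the stations, so positive spanning
persists. Hence we may assume that the cables are in general position. We call
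the result the \emph{base frame}. It has the following properties.

(a) Some combination of the loads with strictly positive coefficients is zero.
This holds because minus the sum of the loads lies in the cone they generate.

(b) It is connected and rigid. Indeed, a functional on $V_\cP$ which kills all
the loads comes from $\kk\oplus\R$. We apply this to $(0,u)$, where $u$ is the
indicator function of a component, and to $(\xi,0)$, where
$\xi\in\bigcap\ker d\ell_e$.

(c) The directions of the cables at each station span the tangent space.
Otherwise (b) would give a non-zero Killing field vanishing at all the other
stations.

\section{Wide embedded nets}\label{sec:wide}

In this section we prove Theorem \ref{nets}. There are four steps.

\subsection{Step 1. Passing to a cover}

\begin{definition}
A vertex of a net is \textbf{paired} if there is a unit vector $a$ such that its
forces can be grouped into pairs $f_i^+,f_i^-$, with sums $g_i$, satisfying
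$$\angle(f_i^\pm,\pm a)<\theta,\qquad 0<|g_i|<2\theta|f_i^+|,\qquad
|\angle(g_i,a)-\pi/2|<\theta .$$
It is \textbf{generic} if, for any three disjoint non-empty sets of its edges
whose union omits at least one edge, the three sums of forces are linearly
independent.
\end{definition}

Both conditions are open.

By the $\R$-component of the relation in (a), its coefficients form a
circulation in the directed graph of cables. Write this circulation as a sum of
simple directed cycles $\Gamma$ with weights $T_\Gamma>0$, and list each cycle
twice with half of its weight. For each cable $c$, number the listed cycles
through $c$ by $k(c,\Gamma)=0,1,\dots$. Choose $m\geq n+3$ larger than all these
numbers.

We define a net with vertex set $\cP\times\mathbb Z_m$. The vertex $(s,\alpha)$
is placed at $x_s$. For each cable $c$ from $s$ to $s'$, each $\Gamma$ through
$c$ and each $\alpha$, there is an edge along $c$ from $(s,\alpha)$ to
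$(s',\alpha+k(c,\Gamma))$ with tension $T_\Gamma$. We call these edges the
\emph{copies} of $c$. The graph is connected and has no multiple edges.

At $(s,\alpha)$ there is one incoming and one outgoing edge for each $\Gamma$
through $s$, so the forces balance by (a). Their velocities $v^-,v^+$ are
distinct and within $\theta$ of $s$. The sum $T_\Gamma(v^+-v^-)$ of their forces
is orthogonal to $v^++v^-$. So every vertex is paired.

\begin{lemma}\label{cover}
This net is rigid. Its frame remains rigid if any one vertex is deleted.
\end{lemma}

\begin{proof}
Let $\xi$ preserve all lengths to first order, in the whole frame or after a
vertex of the sheet $\cP\times\{\alpha\}$ has been deleted. The edges with $k=0$
make each sheet $\beta\neq\alpha$ a copy of the base frame, so there $\xi$
agrees with a Killing field $Y_\beta$. If $\beta,\beta+1\neq\alpha$, the edges
with $k=1$ show that $Y_{\beta+1}-Y_\beta$ is orthogonal to every cable. By (c),
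all $Y_\beta$ equal one field $Y$. A vertex $(s,\alpha)$ is joined to the sheets
$\alpha\pm1$ along every cable at $s$. Using (c) again, $\xi=Y$ there too.
\end{proof}

So we can move the vertices freely by small amounts. We can also make any vertex
$v$ generic by an arbitrarily small perturbation. Since $n+1\geq3$, generic
systems are dense among systems of forces with sum zero. To realize a nearby
system at $v$, move the neighbours of $v$ to obtain the required directions, and
give the edges at $v$ the required tensions. The resulting error at the other
vertices is small and orthogonal to Killing fields. By Lemma \ref{cover} it can
be removed by changing the tensions of the remaining edges.

\subsection{Step 2. Separating the copies and adding ties}
Choose $\eta>0$ so that every cable is longer than $5\eta$ and all its arcs of
length at most $5\eta$ are short. On each cable choose finitely many interior
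points, called \emph{marks}, so that every arc of length $\eta$ has two marks in
its interior. We choose them away from the multiple points of the base frame,
and not conjugate to either end of the cable.

Move $(s,\alpha)$ to $\exp(\delta Y_{s,\alpha})$, where
$Y_{s,\alpha}\in T_{x_s}M$. To first order in $\delta$, a copy $e$ of $c$ is
displaced by a Jacobi field along $c$. Let $J_e$ be its normal part. At a mark
$z$, the value $J_e(z)$ depends linearly and surjectively on the vector $Y$ at
either end of $e$. For a generic choice of the vectors $Y$ we therefore have, at
every mark $z$ of every cable $c$:

(i) the points $J_e(z)$ are distinct, and no three of them are collinear;

(ii) for any copies $e,e'$ of $c$, the vectors $J_{e''}(z)-J_e(z)$ with
$e''\neq e'$ span the normal space.

\noindent
For (i), note that the copies of $c$ form a bipartite graph without multiple
edges, so among any two or three of them one has an endpoint not shared with the
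others. For (ii), note that there are $n$ pairwise disjoint copies which are
disjoint from $e$ and different from $e'$.

For each mark $z$ and each pair of copies of its cable, choose a point $z'$ of
the cable very close to $z$, all these points being distinct. Join the two
points where these copies cross a small normal disc at $z'$ by a short segment.
We call this segment a \emph{tie}. If $\delta$ is small, then by (i) the ties
are disjoint, and they meet the net only at their ends and at nearly right
angles. Moreover, if the points $z'$ are close enough to the marks and $\delta$
is then small enough, the following holds.

\smallskip
(T) \emph{Let $I$ be an arc of length at least $2\eta$ in an edge $e$, and let
$e'$ be any edge. Let $Z$ be a normal Jacobi field on $I$ which is orthogonal to
every tie having one end on $I$ and the other end off $e'$. Then $Z=0$.}
\smallskip

Otherwise, normalizing $Z$ and passing to the limit, we would obtain from (ii) a
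non-zero Jacobi field vanishing at two marks less than $\eta$ apart.

Fix $\delta$. After a much smaller perturbation, the net is in general position
and all its vertices are generic. It is still rigid, its vertices are paired,
and the ties have the properties above.

\subsection{Step 3. Removing multiple points}
Let $\lambda=(\lambda_j)$ be a collection of numbers indexed by the ties. At
either end of the $j$-th tie, let $u_j$ be the unit vector pointing into it.
There is a unique continuous normal field $\xi$ along each edge $e$ which
vanishes at the ends of $e$, is a Jacobi field between the ties, and satisfies
$$T_e[\nabla\xi]=-\lambda_ju_j^\perp$$
at the ends of the ties. Here brackets denote the jump, and $\perp$ the
component normal to $e$. Existence and uniqueness hold because the ends of $e$
are not conjugate.

Subdivide the net into short edges, with the ends of the ties among the
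vertices, and let $\mu$ be the force exerted by the ties with tensions
$\lambda$. At the new vertices, $\xi$ balances the normal part of $\mu$, and the
tangential part can be balanced by jumps in the tension. What remains is
supported at the old vertices and orthogonal to Killing fields. By rigidity it
can be balanced by changing the tensions of the old edges. So if all
$\lambda_j>0$, Lemma \ref{ift} gives a family of nets $\N_s$ which contain the
ties with tensions $s\lambda_j$, and in which the old edges move with initial
velocity $\xi$. These nets are regular for small $s>0$, since surjectivity is an
open condition.

\begin{lemma}\label{separate}
Let $y\neq y'$ be points of the net of Step 2 with the same image, where $y$ is
interior to an edge $e$. The linear map sending $\lambda$ to the component of
$\xi(y)-\xi(y')$ normal to $e$ at $y$ is surjective.
\end{lemma}

\begin{proof}
Let $e'$ be an edge containing $y'$, possibly equal to $e$. Suppose that a
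normal vector $\omega\neq0$ is orthogonal to the image. Let $Z$ be the
continuous normal field along the edges which vanishes at the vertices and is a
Jacobi field except at $y$ and $y'$, with $T_e[\nabla Z]=-\omega$ at $y$ and,
unless $y'$ is a vertex, $T_{e'}[\nabla Z]=\omega^\perp$ at $y'$. Integration by
parts gives
$$0=\langle\omega,\xi(y)-\xi(y')\rangle
=\sum_j\lambda_j\sum_{\text{both ends}}\langle Z,u_j\rangle$$
for all $\lambda$. Since $Z$ vanishes off $e\cup e'$, it is orthogonal to every
tie with one end on $e$ and the other end off $e'$.

The points $y,y'$ cut $e$ into two or three arcs. By (T), $Z$ vanishes on those
of length at least $2\eta$. If there are two arcs, one of them is this long. If
there are three, the middle one is a loop and so is this long. On any remaining
arc $Z$ therefore vanishes at both ends, and hence identically. Thus $Z=0$ on
$e$, which contradicts the jump at $y$.
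\end{proof}

Since $n\geq2$, Lemma \ref{separate} lets us choose positive $\lambda$ so that,
for each of the finitely many pairs $y,y'$, the vector $\xi(y)-\xi(y')$ lies in
none of the planes spanned by the tangent at $y$ and a tangent at $y'$. Then
$\N_s$ is embedded for small $s>0$. Indeed, an intersection could only occur
near such a pair. As the tangents are not parallel, it would occur within $O(s)$
of $y$ and $y'$. Dividing by $s$ and letting $s\to0$ would put
$\xi(y)-\xi(y')$ in one of the excluded planes.

Fix a small $s$. At the new vertices of $\N_s$ the valence is at most three and
the angles are close to $\pi/2$ or $\pi$. The old vertices are still generic and
paired.

\subsection{Step 4. Splitting the vertices}

\begin{lemma}\label{merge}
Let $v$ be a generic vertex of valence at least four in an embedded regular net.
Let $e_1,e_2$ be two of its edges, with forces $f_1,f_2$. For small $s>0$ there
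is an embedded regular net in which $e_1$ and $e_2$ end at a new vertex $v'$,
joined to $v$ by an edge of length $s$. As $s\to0$ the old edges and tensions
converge to the given ones, and the force of the new edge at $v$ converges to
$f_1+f_2$.
\end{lemma}

\begin{proof}
Take as unknowns the old positions and tensions $(x,T)$, and a vector $f$ at
$x_v$ close to $f_1+f_2$. Place $v'$ at $\exp(sf/|f|)$ and give the new edge the
tension $|f|$. The balancing equation at $v'$ is smooth in $(x,T,f,s)$, and for
$s=0$ it says that $f$ is the sum of the forces of $e_1$ and $e_2$. So it
determines $f$. The total forces at the old vertices then form a smooth section
of $\kk_x^\perp$, equal to $\sum T_eb_e$ for $s=0$. By regularity it has
transverse zeros for small $s$. At such a zero the linearization of the full
system has rank $n+1+\dim\kk_x^\perp$, so the new net is regular.

The edges at $v$ have distinct directions, so a new intersection could only
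occur within $O(s)$ of $x_v$. Rescale by $1/s$. In the limit $e_1$ and $e_2$
become rays which lie in the plane spanned by $f_1,f_2$ and miss the origin. The
other old edges become rays from the origin, which by genericity meet this plane
nowhere else. So the net is embedded.
\end{proof}

We call this operation \emph{merging} $f_1$ and $f_2$. It keeps all the old
vertices generic, so it can be repeated.

\begin{proof}[Proof of Theorem \ref{nets}]
Consider an old vertex, with pairs $f_i^\pm$, $0\leq i\leq k$. By (c) we have
$k\geq1$. Assume that $|f_0^+|$ is the largest of the $|f_i^+|$. The Steinitz
lemma \cite{GS} says that vectors of length at most $1$ in $\R^{n+1}$ with sum
zero can be ordered so that all partial sums have length at most $n+1$. Apply it
to $g_0,\dots,g_k$ and then omit $g_0$. We obtain an ordering with
$$|g_1+\dots+g_j|\leq2\theta(n+2)|f_0^+|=|f_0^+|/50\quad\text{for all }j.$$
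So every $h_j=f_0^-+g_1+\dots+g_j$ makes an angle less than $1/20$ with $-a$.

First merge $f_i^+$ and $f_i^-$ for each $i\geq1$. Then merge $h_{j-1}$ and
$g_j$ for $j=1,\dots,k-1$. Up to arbitrarily small errors, the forces at the
resulting vertices are
$$(f_i^+,f_i^-,-g_i),\qquad(-h_j,h_{j-1},g_j),\qquad(f_0^+,h_{k-1},g_k).$$
In each triple the first vector is within $1/20$ of the direction $a$, the
second is within $1/20$ of $-a$, and the third is within $1/20$ of $a^\perp$. So
all angles exceed $\pi/3$. Doing this at every old vertex gives an embedded,
wide and regular net, with vertices close to all those of the base frame.
\end{proof}

\section{Chains of beads}\label{sec:beads}

Fix an embedded wide regular net $\N$. The construction has two parameters. We
first choose a small $\tau>0$, which governs the size of the necks, and then a
small $r>0$. In this section all lengths are multiplied by $1/r$, so we are
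looking for mean curvature $n$. Near $\N$, on balls of bounded radius, the
rescaled metric differs from the Euclidean one by $O(r^2)$ in normal
coordinates. We write $O_\tau$ when a constant may depend on $\tau$.

\subsection{The approximate solution}
Subdivide the graph of $\N$. We call the new vertices and the old ones
\emph{beads}, and the new edges \emph{bonds}. Fix constants $K,c>0$. A
\emph{configuration} assigns to each bead a point $p_i$ in a fixed compact
neighbourhood of $\N$, so that
\begin{equation}\label{conf}
\begin{aligned}
|d(p_i,p_j)-P(\tau T_e)|&\leq K\tau&&\text{if $ij$ is a bond on the edge $e$,}\\
d(p_i,p_j)&\geq2+c&&\text{if $i\neq j$ are not adjacent.}
\end{aligned}
\end{equation}
How small $\tau$ must be will depend on $K$, but the constants in the estimates
of this section will not. Nor will they depend on the number of beads.

For each oriented bond choose a \emph{dislocation} $D_{ij}\in T_{p_i}M$ with
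$|D_{ij}|\leq2C_0\tau$, where $C_0$ is fixed below. Put
$q_{ij}=\exp_{p_i}D_{ij}$. By \eqref{period} and \eqref{conf},
$d(q_{ij},q_{ji})=P(t)$ for some $t=(1+o(1))\tau T_e$. In normal coordinates at
the midpoint of $q_{ij}$ and $q_{ji}$, place a copy of $\mathcal D_t$ with
consecutive bulges centered at these two points.

Identify the geodesic unit sphere $S_i$ about $p_i$ with the round sphere, and
let $\nu_i$ be its position vector. Let $o_{ij}$ be the point of $S_i$ facing
$p_j$. Near $o_{ij}$ let $y$ be the distance from the line of the bond. Let
$\rho_0$ be a small constant depending only on $n$, and let $\chi_{ij}(y)$ be a
cut-off function equal to $1$ for $y\leq3\rho_0$ and to $0$ for $y\geq4\rho_0$.
Over the annulus $\rho_0\leq y\leq5\rho_0$ the Delaunay hypersurface is the
graph of a function $u_{ij}=\langle D_{ij},\nu_i\rangle+O(\tau)$.

Remove the caps $y\leq4\rho_0$ from the spheres. Replace them by the graphs of
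$\chi_{ij}u_{ij}$, continued by the Delaunay necks. We obtain a closed connected
hypersurface $S$ which bounds a compact region. Put
$$\psi_i=1-\sum_j\chi_{ij},\qquad
\cW_{ij}(B)=(\Delta_{S^n}+n)\big(\chi_{ij}\langle B,\nu_i\rangle\big).$$
Linear functions lie in the kernel of $\Delta_{S^n}+n$, so $\cW_{ij}(B)$ is
supported where $3\rho_0\leq y\leq4\rho_0$. We regard $\psi_i$ and $\cW_{ij}(B)$
as functions on $S$.

Let $\rho$ be a weight on $S$ which equals the distance to the axis on the
Delaunay necks and is comparable to $\rho_0$ elsewhere. Let
$|\cdot|_{k,\alpha}$ be the local H\"older norms for the metric scaled by
$\rho^{-2}$, and put
$$\|w\|_2=\sup\rho^{-3/2}|w|_{2,\alpha},\qquad
\|f\|_0=\sup\rho^{1/2}|f|_{0,\alpha}.$$
The mean curvature of $S$ satisfies
\begin{equation}\label{error}
H_S-n=-\sum\cW_{ij}(D_{ij})+E,\qquad\|E\|_0\leq C\tau .
\end{equation}
Here $C$ does not depend on $C_0$. Indeed, outside the gluing annuli the error
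is $O_\tau(r^2)$, and on them $D$ enters $E$ only through terms of size
$O(C_0^2\tau^2)$.

\subsection{The linear problem}
Let $L=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu)$ be the Jacobi operator of $S$.

\begin{lemma}\label{linear}
There is a linear map $f\mapsto(w,B,\lambda)$ such that
$$Lw+\sum\cW_{ij}(B_{ij})+\sum\psi_i\langle\lambda_i,\nu_i\rangle=f,\qquad
\|w\|_2+\max|B_{ij}|+\max|\lambda_i|\leq C\|f\|_0 .$$
\end{lemma}

\begin{proof}
\emph{The catenoid.} The Jacobi operator of the $n$-dimensional catenoid has a
bounded right inverse for these norms (cf.\ \cite{MP1}). We recall why. The
indicial roots are integers, so the operator is Fredholm, and its cokernel
consists of Jacobi fields which are $O(\rho^{1/2-n})$. Separate variables.
Non-zero solutions of angular degree $0$ or $1$ decay no faster than
$\rho^{1-n}$. In degree $1$ there is the positive solution $\rho^{1-n}$, coming
from translations. Dividing by it and using the maximum principle excludes
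solutions of higher degree. So the cokernel is zero. By scaling, the bound does
not depend on the size of the catenoid.

\emph{The necks.} On a neck of radius $\epsilon$ the Euclidean induced metric is
$d\rho^2/(1-h^2)+\rho^2g_{S^{n-1}}$, where by \eqref{first}
$$h=(\epsilon/\rho)^{n-1}+\rho\big(1-(\epsilon/\rho)^n\big),\qquad
|A|^2=n+n(n-1)t^2\rho^{-2n}.$$
For the catenoid with the same waist, $h=(\epsilon/\rho)^{n-1}$. Thus on
$\rho\leq2\rho_0$ the two Jacobi operators differ by $O(\rho_0)$ in operator
norm. Extend functions from this region to the catenoid by reflecting and
cutting off. If $\rho_0$ is small, a Neumann series gives $w_1$ with $Lw_1=f$ on
$\rho\leq2\rho_0$ and $\|w_1\|_2\leq C\|f\|_0$. Cut $w_1$ off between $\rho_0$
and $2\rho_0$. After doing this on every neck, $f_1=f-Lw_1$ vanishes where
$\rho\leq\rho_0$, and can be regarded as a function on the round spheres.

\emph{The spheres.} Choose $\lambda_i$ so that
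$f_1-\psi_i\langle\lambda_i,\nu_i\rangle$ is orthogonal to the linear functions
on $S_i$. Let $v_i$ be the solution, orthogonal to them, of
$(\Delta_{S^n}+n)v_i=f_1-\psi_i\langle\lambda_i,\nu_i\rangle$. Choose $B_{ij}$
so that $v_i-\langle B_{ij},\nu_i\rangle$ and its gradient vanish at $o_{ij}$.
Then $v_i'=v_i-\sum_j\chi_{ij}\langle B_{ij},\nu_i\rangle$ is $O(y^2\|f\|_0)$
near $o_{ij}$, with the corresponding bounds on derivatives. Cut $v_i'$ off at
$y\sim\sigma$ and transplant it to $S$. The cut-off creates an error of norm at
most $C\sigma^{1/2}\|f\|_0$. On $y\geq\sigma$ the operator $L$ converges to
$\Delta_{S^n}+n$ as $\tau,r\to0$.

Adding these functions to $w_1$, and taking $\sigma$ and then $\tau$ and $r$
small, we solve the equation up to an error of norm at most $\|f\|_0/2$.
Iteration finishes the proof.
\end{proof}

\subsection{The non-linear problem}

\begin{proposition}\label{reduce}
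There is a constant $C_0$ with the following property. For every configuration
and every $D$ with $|D_{ij}|\leq2C_0\tau$, some normal graph $\Sigma$ of a
function $w$ over $S$ is embedded and satisfies
\begin{equation}\label{reduced}
H_\Sigma-n=\sum\cW_{ij}(B_{ij}-D_{ij})+\sum\psi_i\langle\lambda_i,\nu_i\rangle,
\end{equation}
where $\|w\|_2$, $|B_{ij}|$ and $|\lambda_i|$ are at most $C_0\tau$. The
hypersurface and the vectors $B,\lambda$ depend continuously on the
configuration and on $D$.
\end{proposition}

\begin{proof}
The graph of $w$ has mean curvature $H_S-Lw+\mathcal Q(w)$. Since $S$ has
bounded geometry at the scale $\rho$, and
$|w|_{2,\alpha}/\rho\leq C\|w\|_2$, we have for small $w,w'$
$$\|\mathcal Q(w)-\mathcal Q(w')\|_0\leq C(\|w\|_2+\|w'\|_2)\|w-w'\|_2 .$$
Apply Lemma \ref{linear} with $f=E+\mathcal Q(w)$. By \eqref{error} the
contraction principle gives a solution of \eqref{reduced} bounded by $C'\tau$,
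with $C'$ independent of $C_0$. We take $C_0=C'$. If the right inverse on the
catenoid is averaged over the symmetries of the catenoid, then every step of the
construction depends continuously on the parameters, and so does the solution.

On a neck, where $\rho\leq2\epsilon$, the graph is $C^1$-small at the scale
$\epsilon$. Farther out the two sheets are separated by a fixed multiple of
$\epsilon+\rho^2$, while
$|w|\leq C\epsilon\rho\leq C\sqrt\epsilon\,(\epsilon+\rho^2)$. Spheres which are
not adjacent are separated by \eqref{conf}. So $\Sigma$ is embedded.
\end{proof}

Cut $\Sigma$ along the graphs over the waists of the necks, and let $\Sigma_i$
be the piece around $p_i$. Define the \emph{residual force} $R_i\in T_{p_i}M$ by
$$\langle R_i,a\rangle=-\frac1{|S^{n-1}|}\int_{\Sigma_i}(H_\Sigma-n)
\langle a,\nu\rangle,$$
where $a$ is extended as a constant field in normal coordinates at $p_i$. The
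matrix $\int\psi_i\,\nu_i\otimes\nu_i$ is uniformly positive definite. Hence
\begin{equation}\label{compare}
C^{-1}|\lambda_i|\leq|R_i|\leq C|\lambda_i|\qquad\text{if }B=D .
\end{equation}

Let $F_{ij}$ be the flux vector \eqref{flux} out of $\Sigma_i$ through the waist
of the bond $ij$, computed in the same coordinates. Put
$z_{ij}=\exp_{p_i}^{-1}p_j$. Comparing vectors by parallel transport along the
bond, we have
\begin{equation}\label{forces}
R_i=\sum_jF_{ij}+O_\tau(r^2),\qquad F_{ji}=-F_{ij}+O_\tau(r^2),\qquad
\Pi(F_{ij})=z_{ij}+O(\tau).
\end{equation}
The first relation is the first variation formula, and the second is a change of
coordinates. For the third, the flux vector of the unperturbed neck is mapped by
$\Pi$ to $z_{ij}+O(\tau)$, because the dislocations are $O(\tau)$. The waist has
measure $O(\tau)$, and $w$ is $O(\tau)$ in $C^1$ at its scale, so $w$ changes
the flux by $O(\tau^2)$. Finally $|d\Pi|=O(1/\tau)$ by \eqref{period}.

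\section{Balancing the beads}\label{sec:balance}

\begin{theorem}\label{glue}
Let $\N$ be an embedded wide regular net, and let $\varepsilon>0$. For every
sufficiently large $H$ there is a smooth closed connected embedded hypersurface
of constant mean curvature $H$ which bounds a compact region and lies within
Hausdorff distance $\varepsilon$ of $\N$.
\end{theorem}

We put $r=n/H$. The quantities $x$, $\ell_e$ and $\xi$ below refer to the
original metric.

\subsection{The system of springs}
Let $x^0$ be the position of $\N$, and put $a_e^0=\ell_e(x^0)/P(\tau T_e)$. For
$a$ near $a^0$ and $x$ near $x^0$ define
$$\Psi_a(x)=\sum_eP^{-1}\big(\ell_e(x)/a_e\big)\,b_e(x).$$
Then $\Psi_{a^0}(x^0)=0$, and the derivative of $\Psi_{a^0}$ at $x^0$ is $-\tau$
times
\begin{equation}\label{hess}
Q+\sum k_e\,d\ell_e^2,\qquad k_e=\big(a_e^0\,\tau P'(\tau T_e)\big)^{-1}.
\end{equation}

\begin{lemma}\label{stiff}
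For small $\tau$ the form \eqref{hess} is non-degenerate on $\kk_{x^0}^\perp$.
\end{lemma}

\begin{proof}
Consider the non-decreasing family $Q_k=Q+k\sum d\ell_e^2$ on
$\kk_{x^0}^\perp$. By regularity $\sum d\ell_e^2$ is positive definite on
$\ker Q_k$. So the number of positive eigenvalues increases at each $k$ for
which $Q_k$ is degenerate. Hence for $k\geq k_0$ the forms $Q_k$ are
non-degenerate and have the same signature. Any form lying between two of them
is non-degenerate as well. By \eqref{period}, $k_e\geq k_0$ for small $\tau$.
\end{proof}

Let $\cB$ be the image under the exponential map of a small closed ball in
$\kk_{x^0}^\perp$, and let $\top$ denote the component tangent to $\cB$. By
Lemma \ref{stiff} we can choose $\cB$, and then a compact neighbourhood
$\mathcal A$ of $a^0$, so that for all $x\in\cB$ and $a\in\mathcal A$
$$\bT_x=T_x\cB\oplus\kk_x,\qquad|\ell_e(x)/a_e-P(\tau T_e)|\leq\tau,$$
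and so that $\Psi_a^\top$ has no zeros on $\partial\cB$ and has degree $\pm1$.
For every small $r$ we can choose integers $N_e$ with $a=(rN_e)\in\mathcal A$.
Divide the edge $e$ into $N_e$ bonds.

For $x\in\cB$ let $\gamma_e^x:[0,1]\to M$ be the corresponding edge. We place
its beads at the points $\exp_{\gamma_e^x(k/N_e)}\xi_k$, where
\begin{equation}\label{box}
\xi_0=\xi_{N_e}=0,\qquad N_e|\xi_{k+1}-\xi_k|\leq2C_1\tau .
\end{equation}
Here vectors are compared by parallel transport along $\gamma_e^x$, and $C_1$ is
fixed in the next lemma. The polygons through the beads are $O(C_1\tau)$-close
to the edges in $C^1$. Since $\N$ is embedded and wide, \eqref{conf} holds, with
$K$ depending on $C_1$.

Let $\mathcal X$ be the set of all $(x,\xi,D)$ with $x\in\cB$, with $\xi$ as in
\eqref{box}, and with $|D_{ij}|\leq2C_0\tau$. It is a finite-dimensional cell.
Write $R^{\rm ver}\in\bT_x$ for the residual forces at the vertices of $\N$, and
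$R^{\rm int}$ for those at the other beads.

\subsection{Chains in equilibrium}

\begin{lemma}\label{apriori}
There is a constant $C_1$ with the following property. Suppose that vectors
$F_{ij}$ satisfy the last two relations of \eqref{forces}, and that
$\sum_jF_{ij}=O_\tau(r^2)$ at the interior beads of an edge. Then
$N_e|\xi_{k+1}-\xi_k|\leq C_1\tau$ on this edge.
\end{lemma}

\begin{proof}
There are $O(1/r)$ bonds, so the forward vectors $F_{ij}$ are parallel along the
polygon up to $O_\tau(r)$. Parametrize the polygon by $[0,1]$. By the last
relation of \eqref{forces}, its velocity is a parallel field up to $O(\tau)$. By
Gronwall's inequality it is $O(\tau)$-close in $C^1$ to a geodesic. This
geodesic is close to $\gamma_e^x$, and its endpoints are within $O(\tau)$ of
those of $\gamma_e^x$. Since the latter are not conjugate, the two geodesics are
$O(\tau)$-close. None of these constants depends on the one in \eqref{box}.
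\end{proof}

The errors in Lemma \ref{apriori} do not tend to zero with $r$, and they may be
larger than $\cB$. The next lemma gives the precision that we need.

\begin{lemma}\label{limit}
Fix $\tau$. On the set where $B=D$ and $R^{\rm int}=0$, the difference
$R^{\rm ver}-\Psi_a(x)$ tends to zero uniformly as $r\to0$.
\end{lemma}

\begin{proof}
Take a sequence of points of this set with $r\to0$, and fix an edge $e$. We may
assume that $x$ and $a$ converge. As in Lemma \ref{apriori}, we may also assume
that the forward flux vectors converge, in a parallel frame along the polygon,
to a single vector $F\neq0$. By \eqref{compare} the interior beads have mean
curvature $n$.

Center the rescaled hypersurfaces at beads whose distance from the ends of the
chain tends to infinity. By elliptic estimates a subsequence converges to an
embedded infinite chain $\Sigma'\subset\R^{n+1}$ with mean curvature $n$ and
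flux vector $F$. We claim that $\Sigma'$ is a Delaunay hypersurface. The
argument follows \cite{KKS}.

The flux $\Phi$ is the same for all waists. Let $J$ be a skew-symmetric matrix.
If $c$ is a point on a waist, then the flux of the field $y\mapsto J(y-c)$ is at
most $C|J|$ in absolute value. So $|\langle F,J(c-c')\rangle|\leq2C|J|$ for
points $c,c'$ on any two waists. Hence $\Sigma'$ lies in a solid cylinder
parallel to $F$.

Consider the points $c$ such that $\Phi$ vanishes on the rotations about $c$ in
all planes containing the direction $F$. They form a line $l$ parallel to $F$.
Any hyperplane of symmetry of $\Sigma'$ which is parallel to $F$ contains $l$,
since the reflection preserves $\Phi$. The translates of $\Sigma'$ along $F$ and
their limits form a compact family, whose members all have the same line $l$.

Move a hyperplane parallel to $F$ in from infinity, and apply Alexandrov
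reflection to all members of the family at once. By compactness, a first contact
occurs at a finite point of some member. By the maximum principle that member is
symmetric, so the hyperplane contains $l$. Thus reflection can be continued up
to $l$ from either side, and $\Sigma'$ is symmetric in every hyperplane through
$l$. This proves the claim.

Each bead of $\Sigma'$ accounts for one period. It follows that for any fixed
$m$ and small $r$, any $m$ consecutive vectors $z_{ij}$ which are more than
$\sqrt{N_e}$ bonds from the ends add up to $m\Pi(F)+O(1)$, with a constant
independent of $m$. So the polygons converge to a geodesic with velocity
$a_e\Pi(F)$. This geodesic is close to $\gamma_e^x$ and has the same endpoints,
so it equals $\gamma_e^x$. Thus $F$ is tangent to the edge and
$P(|F|)=\ell_e(x)/a_e$. The first relation of \eqref{forces} at the vertices now
gives the lemma.
\end{proof}

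\subsection{Proof of Theorem \ref{glue}}
Consider the map
$$\big((R^{\rm ver})^\top,\ R^{\rm int},\ D-B\big)$$
on $\mathcal X$. We compute its degree by two homotopies.

First deform the first component linearly to $\Psi_a^\top(x)$. At a zero of this
homotopy $B=D$ and $R^{\rm int}=0$. So $|D_{ij}|\leq C_0\tau$, the conclusion of
Lemma \ref{apriori} holds, and $x\notin\partial\cB$ for small $r$ by Lemma
\ref{limit}. Thus there are no zeros on $\partial\mathcal X$.

Next, for $s$ going from $1$ to $0$, put
$F_{ij}^s=\Pi^{-1}\big(s\Pi(F_{ij})+(1-s)z_{ij}\big)$. Replace the last two
components by
$$\sum_jF_{ij}^s+s\Big(R_i-\sum_jF_{ij}\Big)\qquad\text{and}\qquad D-sB .$$
The vectors $F^s_{ij}$ satisfy the last two relations of \eqref{forces}. So
Lemma \ref{apriori} applies, and again there are no zeros on
$\partial\mathcal X$.

For $s=0$ the last two components vanish exactly when $D=0$ and the beads on
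each edge are equally spaced along a geodesic, that is, when $\xi=0$. For fixed
$x$ this zero is non-degenerate, because an element of the kernel is a Jacobi
field vanishing at both ends of an edge. So the degree is $\pm1$, and the
original map has a zero.

At this zero $\Sigma$ has mean curvature $n$, except for the terms
$\psi_v\langle\lambda_v,\nu_v\rangle$ at the vertices of $\N$. Since $\Sigma$
bounds a compact region, $\int_\Sigma(H_\Sigma-n)\langle Y,\nu\rangle=0$ for
every $Y\in\kk$. On a single bead $Y$ is constant up to $O(r)\|Y\|$. By
\eqref{compare} this gives
$$|\langle R^{\rm ver},Y(x)\rangle|\leq Cr\|Y\|\,|R^{\rm ver}| .$$
But $R^{\rm ver}$ is orthogonal to $T_x\cB$, and $\bT_x=T_x\cB\oplus\kk_x$.
Hence $R^{\rm ver}=0$ for small $r$, and all $\lambda_i$ vanish.

In the original metric $\Sigma$ has constant mean curvature $n/r=H$. It is
smooth by elliptic regularity and embedded by Proposition \ref{reduce}. Its
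Hausdorff distance from $\N$ is $O(\tau+r+\operatorname{diam}\cB)$. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{end}
Theorem \ref{main} follows from Theorems \ref{nets} and \ref{glue}, each applied
with $\varepsilon/2$.

To count the hypersurfaces, fix $k$. Taking $m$ large in Section \ref{sec:wide},
we may assume that the trivalent vertices cut $\N$ into at least $k$ arcs. Each
$N_e$ can be chosen among at least $cH$ consecutive integers. The graph of beads
and bonds can be read off from $\Sigma$, since the necks are the places where
the rescaled curvature is large. Therefore $\Sigma$ determines the numbers of
beads on the arcs up to a permutation. This gives at least $c'H^k$ distinct
hypersurfaces for all large $H$.

Finally, suppose that $\liminf_{R\to\infty}\mathrm{Vol}(B_R(x))/R=0$. Let
$W\subset SM$ be a bounded non-empty open set, and let $T>0$. The sets
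$\phi_{jT}(W)$, $j\geq0$, have equal Liouville measure, and the first $j$ of
them lie over a ball of radius $jT+C$. So they cannot be disjoint. Thus $W$
returns to itself at arbitrarily large positive and negative times, and
recurrent vectors are dense by the Baire category theorem. Corollary \ref{cor}
follows by applying Theorem \ref{main} to an exhaustion of $M$ by compact sets,
with $\varepsilon\to0$. \qed

\end{document}
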